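\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\ve{\varepsilon}
\def\E{\mathcal E}
\def\D{\mathcal D}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Instability of Plane Detonations at Large Activation Energy:\\
Transport Between Shock and Fire Causes Oscillations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A detonation is a shock wave sustained by the chemical reaction that it
ignites. Its standard model, due to Zel'dovich, von Neumann and D\"oring,
couples the Euler equations of an ideal gas to one Arrhenius reaction.
Computations and formal expansions have indicated since the 1960s that the
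steady wave is unstable to one-dimensional perturbations when the activation
energy is large. We prove this for every overdriven or Chapman--Jouguet wave
whose burnt gas is hotter than the gas immediately behind the shock. The heat
release concentrates at a point some distance behind the shock, and the waves
travelling between these two sites form a delayed feedback loop. We solve the
limiting problem in closed form and show that the unstable eigenvalues
converge to the roots of a scalar characteristic equation. There is a slow
real unstable mode, and both the number and the growth rate of the oscillatory
unstable modes tend to infinity. For overdriven waves we also prove nonlinear
instability, and show that, as the heat release increases, stability is lost
through a pair of nonzero imaginary eigenvalues.
\end{abstract}

\section{Introduction}

A detonation in a reactive gas consists of a leading shock, which heats the
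gas, and a reaction zone, whose heat release drives the shock. The
Zel'dovich--von Neumann--D\"oring (ZND) model represents this structure by a
steady travelling wave \cite{FD}. Observed detonations are seldom steady. They
develop cells across the front, and they can also pulsate, or gallop, in the
direction of propagation. The pulsations are attributed to the sensitivity of
the reaction rate to temperature, which is measured by the activation energy.

The linear stability problem was formulated by Erpenbeck \cite{E62}.
Computations by Erpenbeck \cite{E64}, Lee and Stewart \cite{LS} and Sharpe
\cite{Sh} show more and more unstable one-dimensional modes as the activation
energy increases. In this limit the profile approaches a square wave: a nearly
inert induction zone ends in a thin layer of rapid reaction, called the fire.
Zaidel \cite{Za} and Erpenbeck \cite{E63} studied models in which this
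structure is postulated. By formal asymptotics, Buckmaster and Ludford
\cite{BL} found a slowly growing mode, and Buckmaster and Neves \cite{BN}
derived a limiting eigenvalue problem with oscillatory unstable modes; see
also Short \cite{Short}.

The rigorous one-dimensional theory has given stability results and
conditional results. Zumbrun \cite{Z12} proved high-frequency bounds, and
spectral stability for small heat release and for high overdrive. The
low-frequency analysis of Lyng and Zumbrun \cite{LZ} and of Jenssen, Lyng and
Williams \cite{JLW} yields a stability index, but for an ideal gas the index
does not detect instability. Zumbrun \cite{Z11} related the viscous spectrum
to the ZND spectrum. Texier and Zumbrun \cite{TZ} obtained galloping viscous
waves under the assumption that a pair of eigenvalues crosses the imaginary
axis. The instabilities established by Lafitte, Williams and Zumbrun
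\cite{LWZ}, following Erpenbeck, require short transverse waves and do not
occur in one dimension. One-dimensional instability at large activation energy
is recorded as an open problem in the survey \cite{Z17}. We know of no later
proof, nor of a proof of one-dimensional instability of this model for any
parameter values.

Our approach comes from the analysis of a gene regulatory network by Chaplain,
Ptashnyk and Sturrock \cite{CPS}, which builds on Dancer \cite{Da}. There a
sensitive reaction is confined to a small site, and the movement of molecules
to and from that site supplies the delay needed for oscillation. The site is
shrunk to a Dirac mass, the limiting eigenvalue problem is reduced to one
explicit scalar equation, and its roots are carried back to the original
problem. For a detonation the small site is the fire, and the signals are
sound and entropy waves. Two new difficulties arise. The sensitivity of the
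site becomes infinite in the limit, and the site has a non-integrable tail in
the induction zone. We deal with both by taking the displacement of the
reaction as an unknown.

In this paper we settle the problem for all waves whose profile tends to a
square wave. Section~2 presents the model and the concentration of the heat
release. Section~3 contains the main result, Theorem~\ref{main}, together with
the convergence to the limiting characteristic equation and the location of
its roots. Section~4 treats the onset of the instability and its nonlinear
growth. No step relies on numerical computation.

\section{The Mathematical Model of a Plane Detonation}

In the Lagrangian mass coordinate $x$ the model is
\begin{equation}\label{znd}
\partial_tU+\partial_xF(U,z)=0,\qquad \partial_tz=-r,\qquad r=k\,z\,e^{-\E/T},
\end{equation}
where
\[
U=\big(\tau,\;u,\;e+\tfrac12u^2+qz\big),\qquad F=(-u,\;p,\;pu),\qquad
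p\tau=T=(\gamma-1)e .
\]
Here $\tau,u,p,e,T$ are the specific volume, velocity, pressure, internal
energy and temperature, and $z$ is the fraction of unburnt gas. The constants
are the ratio of specific heats $\gamma>1$, the heat release $q>0$, the
activation energy $\E>0$ and the rate constant $k>0$.

We write $\nabla$ for the gradient in $U$ at fixed $z$. The matrix
$A=\nabla F$ has eigenvalues $\pm c$ and $0$, where $c^2=\gamma p/\tau$, with
left eigenvectors
\[
n_\pm=\nabla p\pm c\nabla u,\qquad n_0=\nabla p+c^2\nabla\tau .
\]
We shall use the identities
\begin{equation}\label{grad}
\nabla p=\frac1\tau\big(-p,\,-(\gamma-1)u,\,\gamma-1\big),\qquad
\nabla T=\frac\tau\gamma\Big(n_0+\frac{\gamma-1}2(n_++n_-)\Big).
\end{equation}

A shock moves with speed $s>0$ into a constant state $U_0$ with $u_0=0$,
$p_0>0$ and $z=1$, in which the reaction is switched off. Across the shock $z$
is continuous and $s[U]=[F]$. Hence the state just behind it, the von Neumann
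state $U_N(s)$, is given by
\[
\tau_N=\frac{(\gamma-1)\tau_0+2\gamma p_0/s^2}{\gamma+1},\qquad
u_N=s(\tau_0-\tau_N),\qquad p_N=p_0+su_N .
\]
We choose units in which the steady wave has speed $s=1$. Its Mach number is
then $m^{-1/2}$, where $m=\gamma p_0/\tau_0\in(0,1)$. At $s=1$ we have
\begin{equation}\label{shock}
c_N^2=\frac{2\gamma-(\gamma-1)m}{\gamma-1+2m},\qquad
\partial_s(\tau_N,u_N,p_N)=\frac{2\tau_0}{\gamma+1}\,(-2m,\;1+m,\;2).
\end{equation}

The steady wave $(\bar U,\bar z)$ is a function of $y=t-x>0$, and a prime
denotes $d/dy$. Along it $\bar U-\bar F$ is constant and $\bar z'=-\bar r$.
With $P=p_0+\tau_0$ this gives
\begin{equation}\label{rayleigh}
\bar u=\tau_0-\bar\tau,\qquad \bar p=P-\bar\tau,\qquad
h(\bar\tau)=h(\tau_N)+q(1-\bar z),
\end{equation}
where
\[
h(\tau)=\frac{\gamma\tau(P-\tau)}{\gamma-1}+\frac{\tau^2}2,\qquad
\frac{dh}{d\tau}=\frac{\tau(c^2-1)}{\gamma-1}.
\]
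The parabola $h$ has its maximum at the sonic point
$\tau_*=\gamma P/(\gamma+1)>\tau_N$. The wave therefore exists for
$q\le q_{CJ}:=h(\tau_*)-h(\tau_N)$. As $y\to\infty$, $\bar z$ decreases
exponentially to $0$ and $\bar\tau$ increases to a burnt value
$\tau_b\le\tau_*$, with $\bar c>1$ for all finite $y$. The wave is
\emph{overdriven} if $q<q_{CJ}$, and then $c_b>1$. It is a
\emph{Chapman--Jouguet} wave if $q=q_{CJ}$, and then $c_b=1$. As a function of
$\bar z$, the state $\bar U$ does not depend on $k$ or $\E$.

Our only hypothesis is
\begin{equation}\tag{H}
T_b>T_N .
\end{equation}
Since $\bar T=\bar\tau(P-\bar\tau)$ is concave in $\bar\tau$, (H) implies
$\bar T>T_N$ for $\bar z<1$. It also implies $\tau_N<P/2$, which is the same
as $c_N^2>\gamma$.

\begin{remark}
Condition (H) is equivalent to $\tau_N+\tau_b<P$. It holds for all
$q\in(0,q_{CJ}]$ if $m<\gamma(2-\gamma)/(2\gamma-1)$. For $\gamma=7/5$ this
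includes every Mach number above $1.5$, and for $\gamma=5/3$ every Mach number
above $2.1$.
\end{remark}

We fix $\gamma,\tau_0,p_0,q$ and let $\E\to\infty$. Changing $k$ only rescales
$x$ and $t$, and we make the usual choice $\bar z(1)=1/2$. Thus the unit of
time is the half-reaction time. Define
\[
\phi(z)=\frac1{T_N}-\frac1{\bar T(z)},\qquad
\theta=\E\,\Big|\frac{d\phi}{dz}(1)\Big|,\qquad w(y)=\theta\,(1-\bar z(y)).
\]
Since $c_N^2>\gamma$, the parameter $\theta$ is a fixed positive multiple of
$\E$. By (H) there is $a>0$, independent of $\E$, such that
$\E\phi(z)\ge a\theta(1-z)$ on $[0,1]$. The following lemma shows that the
heat release $q\bar r$ is a Dirac sequence at $y=1$, and describes its tail.

\begin{lemma}\label{profile}
As $\E\to\infty$ we have $w'\to1/(1-y)$ locally uniformly on $[0,1)$.
Moreover, with $C$ independent of large $\E$,
\[
w(y)\le C\big(1+|\log(1-y)|\big)\ \text{ for }0\le y<1,\qquad
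\bar r\ge\bar z/\ve\ \text{ for }y\ge1,
\]
where $\ve=2\theta e^{-a\theta/2}$.
\end{lemma}

\begin{proof}
Put $f(w)=z^{-1}e^{-\E\phi(z)}$, where $z=1-w/\theta$. Then $f\to e^{-w}$
locally uniformly, and $f\le2e^{-aw}$ on $[0,\theta/2]$. The rate equation
reads $w'=I/f(w)$, where $I=\theta ke^{-\E/T_N}$. The normalisation of $k$
gives $I=\int_0^{\theta/2}f\,dw\to1$. Hence
$1-y=I^{-1}\int_w^{\theta/2}f$ converges to $e^{-w}$ and is at most
$Ce^{-aw}$, which proves the statements about $w$. For $y\ge1$ we have
$\bar r=\theta^{-1}I\bar z\,e^{\E\phi}\ge\bar z/\ve$.
\end{proof}

\section{Linearised Stability Analysis}

We displace the shock to $y=\psi e^{\lambda t}$ and perturb the wave by
$e^{\lambda t}(\delta U,\delta z)$. Linearising \eqref{znd} and the jump
conditions gives
\begin{equation}\label{lin}
\begin{aligned}
&\lambda\,\delta U+(\delta U-\delta F)'=0,\qquad
\lambda\,\delta z+\delta z'=-\delta r\qquad\text{for }y>0,\\
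&(\delta U-\delta F)(0)=\lambda\psi\,(U_N-U_0),\qquad
\delta z(0)=\psi\,\bar r(0).
\end{aligned}
\end{equation}
A number $\lambda$ with $\Re\lambda>0$ is an \emph{unstable eigenvalue} if
\eqref{lin} has a nontrivial bounded solution. If $\psi=0$ the solution
vanishes, so we take $\psi=1$.

The coefficients of \eqref{lin} are exponentially large in the fire. To remove
them we introduce the displacement $\xi$ of the level sets of $z$, in the
spirit of Alinhac's good unknown \cite{Al}. We set
\[
\delta z=-\xi\bar z',\qquad \delta U=\tilde U-\xi\bar U',\qquad
\delta U-\delta F=\lambda j .
\]
Since $(\bar U-\bar F)'=0$, we have $\tilde U=\lambda Bj$, where
$B=(I-A)^{-1}$ is evaluated on the wave. Also
$\delta r=\bar r\,\E\bar T^{-2}\nabla T\cdot\tilde U-\xi\bar r'$. The terms
containing $\bar r'$ cancel, and \eqref{lin} becomes
\begin{equation}\label{good}
\begin{aligned}
j'&=-\lambda Bj+\xi\,\bar U', & j(0)&=U_N-U_0,\\
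\xi'&=-\lambda\xi-\lambda\,\E\,\bar T^{-2}\,\nabla T\cdot Bj,\qquad & \xi(0)&=1 .
\end{aligned}
\end{equation}
The matrix $B$ has left eigenvectors $n_i$ and eigenvalues $\beta_i$, where
\[
\beta_+=\frac1{1-c}<0,\qquad \beta_-=\frac1{1+c},\qquad \beta_0=1 .
\]
We put $j_i=n_i\cdot j$ and $\rho(y)=\exp\big(\lambda\int_1^y\beta_+\big)$. The
stability function is the amplitude of the sound wave arriving from the burnt
gas,
\begin{equation}\label{evans}
\D(\lambda)=\lim_{y\to\infty}\rho(y)\,j_+(y).
\end{equation}

\begin{lemma}\label{stabfun}
For $0<q\le q_{CJ}$ the limit \eqref{evans} exists and is holomorphic in
$\Re\lambda>0$. Its zeros are exactly the unstable eigenvalues, and the
eigenfunctions decay exponentially.
\end{lemma}

\begin{proof}
Let $d=\tau_b-\bar\tau$. By \eqref{rayleigh}, and because $h$ is quadratic,
\[
h_\tau(\bar\tau)\,\bar\tau'=q\bar r,\qquad
q\bar z=\tfrac12d\,\big(h_\tau(\bar\tau)+h_\tau(\tau_b)\big),\qquad
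h_\tau(\bar\tau)=h_\tau(\tau_b)+\tfrac{\gamma+1}{\gamma-1}\,d .
\]
Here $h_\tau(\tau_b)\ge0$, and $h_\tau(\bar\tau)$ is comparable to
$1/|\beta_+|$. Therefore, with constants independent of $\E$,
\begin{equation}\label{compare}
\bar\tau'\asymp\bar r\,|\beta_+|,\qquad d\asymp\bar z\,|\beta_+|,\qquad
|\beta_+|\le C/d .
\end{equation}

The vectors $n_i$ and $\bar U$ are smooth functions of
$\bar\tau\in[\tau_N,\tau_b]$, also in the Chapman--Jouguet case. Hence
$X_i=\rho j_i$ and $Y=\rho\xi$ satisfy
\begin{equation}\label{XY}
\begin{aligned}
X_i'&=-\lambda(\beta_i-\beta_+)X_i+\bar\tau'\,(\mathsf MX+\mathsf bY)_i,\\
Y'&=-\lambda(1-\beta_+)\big(Y+\E\,\mathsf l\cdot X\big),
\end{aligned}
\end{equation}
where $\mathsf M,\mathsf b,\mathsf l$ are bounded independently of $\E$ and
$\lambda$. Note that $0\le\beta_i-\beta_+\le1-\beta_+$.

Let $\lambda$ lie in a sector
$\Sigma=\{0<|\lambda|\le L,\ |\arg\lambda|\le\varphi\}$ with $\varphi<\pi/2$.
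For $y\ge1$ put
\[
\chi(y)=\min\Big\{1,\int_1^y(1-\beta_+)\Big\},\qquad
X^*(y)=\sup_{[1,y]}|X|,\qquad M=|j(1)|+|\xi(1)| .
\]
On $\Sigma$ we have
$|\lambda|\int_0^\Lambda e^{-\sigma\Re\lambda}d\sigma\le C\min\{1,\Lambda\}$.
Variation of constants in the second equation of \eqref{XY} thus gives
\begin{equation}\label{Yest}
|Y(y)-Y(1)|\le C\chi(y)\big(M+\E X^*(y)\big).
\end{equation}
We insert this in the first equation. Since $\int\bar\tau'\,dy\le\tau_b$,
Gronwall's inequality yields
\begin{equation}\label{Xest}
X^*\le CM\exp\Big(C\E\int_1^\infty\chi\,\bar\tau'\,dy\Big).
\end{equation}
It follows that $X_+'=O(\bar\tau')$. So the limit exists, locally uniformly in
$\lambda$, and is holomorphic.

Now fix $\lambda$ and $\E$. Formula \eqref{evans} defines a linear functional
on the four-dimensional space of solutions of the differential equations in
\eqref{good}. It is not zero: the solution with
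$(X_+,X_0,X_-,Y)=(1,0,0,0)$ at a large point $y_0$ has
$X_+=1+O(d(y_0))$ on $[y_0,\infty)$. It vanishes whenever $j$ is bounded,
because $\rho\to0$.

It remains to construct a three-dimensional space of decaying solutions. On
$[y_0,\infty)$ we use the norm
$\sup e^{\eta(y-y_0)}(|\beta_+j_+|+|j_0|+|j_-|)$, where
$0<\eta<\Re\lambda\,\inf\beta_-$. Prescribe $j_0,j_-,\xi$ at $y_0$. Given $j$,
integrate the equation for $\xi$ forwards. Then recompute $j_0$ and $j_-$
forwards, and $j_+$ by
\[
j_+(y)=-\int_y^\infty\exp\Big(\lambda\int_y^\sigma\beta_+\Big)\,
\bar\tau'\,(\mathsf Mj+\mathsf b\xi)_+\,d\sigma ,
\]
where $j$ on the right stands for the vector $(j_i)$. By \eqref{compare} we
have $\bar\tau'\le C\bar z|\beta_+|\le Cd$. Consequently
$|\beta_+j_+|(y)\le Cd(y)\sup_{[y,\infty)}(|j|+|\xi|)$, and the map has
Lipschitz constant $O(d(y_0))$. For large $y_0$ it is a contraction. Its fixed
points form the required space, and for them $\tilde U=\lambda Bj$, $\delta U$
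and $\delta z$ decay exponentially. By a count of dimensions this space is the
kernel of the functional.
\end{proof}

The multiplicity of an eigenvalue means its order as a zero of $\D$. We now
define the limiting characteristic function. With $c=c_N$ let
\begin{equation}\label{const}
\begin{gathered}
K=\frac{c^2-1}{c^2-\gamma},\qquad \nu_0=0,\qquad \nu_\pm=\frac c{c\mp1},\qquad
\alpha_\pm=\mp\frac{(\gamma-1)(c\pm1)}{2(c^2-\gamma)},\\
a_0=2(1-c^2m),\qquad a_\pm=\frac{\gamma-1}2\big(2\pm c(1+m)\big).
\end{gathered}
\end{equation}
In terms of the values of $\beta_\pm$ at the von Neumann state,
$\nu_\pm=1-\beta_\pm$ and $\alpha_\pm=K(\gamma-1)\beta_\pm/2$. Also
$\alpha_++\alpha_-=1-K$, and \eqref{shock} gives
$a_0=2(\gamma-1)(1-m)^2/(\gamma-1+2m)>0$. Set
\begin{equation}\label{R}
R(\lambda)=\frac1{2\pi i}\oint e^{\lambda\sigma}\,\frac{\Phi(\sigma)}\sigma
\sum_{i\in\{0,+,-\}}\frac{a_i}{\sigma-\nu_i}\,d\sigma,\qquad
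\Phi(\sigma)=\prod_\pm\Big(1-\frac{\nu_\pm}\sigma\Big)^{-\alpha_\pm}.
\end{equation}
The contour surrounds $[0,\nu_+]$ anticlockwise and $\Phi(\infty)=1$. The
function $R$ is entire and depends only on $\gamma$ and $m$. Expanding the
integrand at infinity gives $R(0)=0$ and $R'(0)=a_0+2(\gamma-1)>0$.

\begin{theorem}\label{main}
Let $0<q\le q_{CJ}$ and assume \textup{(H)}. Then the detonation is
spectrally unstable to one-dimensional perturbations for all sufficiently
large $\E$. More precisely, the following hold as $\E\to\infty$.
\begin{enumerate}
\item[(i)] There is a simple real eigenvalue $\lambda_0>0$, and $\E\lambda_0$
converges to a positive constant.
\item[(ii)] Let $\mathcal O$ be a bounded open set whose closure lies in
$\Re\lambda>0$, with $R\ne0$ on $\partial\mathcal O$. For large $\E$ the
number of eigenvalues in $\mathcal O$ equals the number of zeros of $R$ in
$\mathcal O$, both counted with multiplicity.
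\item[(iii)] For every $N$ and all sufficiently large $\E$ there are at least
$N$ conjugate pairs of non-real eigenvalues with $\Re\lambda>N$.
\end{enumerate}
\end{theorem}

\begin{proof}
We use Theorems~\ref{limit} and~\ref{roots} below. By Hurwitz's theorem, the
second limit in Theorem~\ref{limit} gives exactly one zero of
$\zeta\mapsto\D(\zeta/\theta)$ near $C_2/(C_1R'(0))>0$. This zero is real
because $\D(\bar\lambda)=\overline{\D(\lambda)}$, which proves (i). The first
limit gives (ii) by Rouch\'e's theorem. Statement (iii) follows from (ii) and
Theorem~\ref{roots}.
\end{proof}

\begin{theorem}\label{limit}
Under the assumptions of Theorem~\ref{main} there are constants $C_1,C_2>0$
such that, as $\E\to\infty$,
\[
\theta^{-1}\D(\lambda)\to-C_1e^{-\lambda}R(\lambda),\qquad
\D(\zeta/\theta)\to C_2-C_1R'(0)\,\zeta ,
\]
locally uniformly in $\Re\lambda>0$ and in $\Re\zeta>0$ respectively.
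\end{theorem}

\begin{proof}
\emph{Step 1: the second half of the reaction acts as a point source.}
For $y\ge1$, Lemma~\ref{profile} and \eqref{compare} give
$-d'=\bar\tau'\ge d/(C\ve)$ and $1-\beta_+\le C/d$. Hence $\chi\le C\ve/d$.
As $\chi\le1$, also $\chi\le C(\ve/d)^{1/2}$, and so
\[
\int_1^\infty\chi\,\bar\tau'\,dy\le C\sqrt\ve .
\]
Since $\E\sqrt\ve\to0$, estimates \eqref{Yest} and \eqref{Xest} give
$X^*\le CM$ and $|Y-Y(1)|\le C\E\chi M$, uniformly for $\lambda\in\Sigma$.

Let $X^0_i=n_i\cdot\big[j(1)+\xi(1)(\bar U(y)-\bar U(1))\big]$. This solves the
first equation of \eqref{XY} with $\lambda=0$ and $Y\equiv Y(1)$. The
difference $Z=X-X^0$ vanishes at $y=1$ and satisfies
\[
Z_i'=-\lambda(\beta_i-\beta_+)(Z_i+X_i^0)
+\bar\tau'\,\big(\mathsf MZ+\mathsf b\,(Y-Y(1))\big)_i .
\]
Variation of constants gives
\[
|Z(y)|\le CM\chi(y)+C\int_1^y\bar\tau'|Z|+C\E\sqrt\ve\,M .
\]
For the component $Z_+$ the term $CM\chi$ is absent. Gronwall's inequality now
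yields $\int_1^\infty\bar\tau'|Z|\le C\E\sqrt\ve\,M$, and then
$|Z_+|\le C\E\sqrt\ve\,M$. Writing $n_b$ for $n_+$ at the burnt state, we
conclude that on $\Sigma$
\begin{equation}\label{point}
\D=\D_0+O(\E\sqrt\ve\,M),\qquad
\D_0(\lambda):=n_b\cdot\big[j(1)+\xi(1)(U_b-\bar U(1))\big].
\end{equation}
The function $\D_0$ is entire, since it is defined by \eqref{good} on $[0,1]$.

\medskip
\emph{Step 2: convergence in the induction zone.}
Let $|\lambda|\le L$ and put $\Xi=\xi/\theta$. On $[0,1]$ system \eqref{good}
reads
\[
j'=-\lambda Bj+\Xi\,w'\,b,\qquad \Xi'=-\lambda\Xi-\lambda\,l\cdot j,\qquad
\Xi(0)=1/\theta ,
\]
where $b=-d\bar U/dz$ and $l\cdot j=(\E/\theta)\bar T^{-2}\nabla T\cdot Bj$.
The coefficients $B,b,l$ are smooth functions of $\bar z\in[1/2,1]$ that do
not depend on $\E$.

Let $\Xi^*(y)=\sup_{[0,y]}|\Xi|$. As $w$ is increasing, Gronwall's inequality
in the first equation gives $|j|\le C(1+\Xi^*w)$. The second equation then
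gives $\Xi^*(y)\le C+C\int_0^y(1+w)\Xi^*$. By Lemma~\ref{profile}, $w$ is
dominated by a fixed integrable function. Therefore
\begin{equation}\label{dom}
|\Xi|\le C,\qquad |j|+|\Xi'|\le C\big(1+|\log(1-y)|\big),\qquad M\le C\theta .
\end{equation}

On compact subsets of $[0,1)$ the coefficients converge uniformly. So
$(j,\Xi)$ converges there to the solution of
\begin{equation}\label{limsys}
\begin{aligned}
j'&=-\lambda B_Nj+\frac{\Xi}{1-y}\,b_N,\qquad & j(0)&=U_N-U_0,\\
\Xi'&=-\lambda\Xi-\lambda\,l_N\cdot j, & \Xi(0)&=0 ,
\end{aligned}
\end{equation}
which we denote by $(j_\infty,\Xi_\infty)$. By \eqref{dom}, $\Xi_\infty$ is
continuous on $[0,1]$, and $\Xi\to\Xi_\infty$ uniformly on $[0,1]$ and in
$|\lambda|\le L$.

The measures $\bar U'\,dy$ on $[0,1]$ have bounded total variation and
concentrate at $y=1$. Integrating the equation for $j$ and using \eqref{dom},
we obtain
\[
\theta^{-1}j(1)=\int_0^1\Xi\,\bar U'\,dy+O(\theta^{-1})
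\longrightarrow\Xi_\infty(1)\,\big(\bar U|_{z=1/2}-U_N\big).
\]
Hence, uniformly in $|\lambda|\le L$,
\begin{equation}\label{D0}
\theta^{-1}\D_0\to\Xi_\infty(1)\;n_b\cdot(U_b-U_N).
\end{equation}

\medskip
\emph{Step 3: solution of the limit problem.}
In this step all coefficients are taken at the von Neumann state. Let
$Q=(\gamma-1)q/\tau_N$. Differentiating the relation
$\bar U-\bar F=\text{const}$ in $z$ gives $b=QB(0,1,u)^{\mathsf T}$. By
\eqref{grad} we then have $n_0\cdot b=0$ and
$n_\pm\cdot b=\pm c\beta_\pm Q=-\nu_\pm Q$. From \eqref{rayleigh} we find
$d\bar T/dz=-\tau Q/(\gamma K)$, so that
\[
l\cdot j=\frac1Q\big(Kj_0+\alpha_+j_++\alpha_-j_-\big).
\]
For the solution of \eqref{limsys} put
\[
H=e^{\lambda y}\Xi,\qquad v_0=-\frac KQ\,e^{\lambda y}j_0,\qquad
v_\pm=-\frac{\alpha_\pm}Q\,e^{\lambda y}j_\pm .
\]
Then
\begin{equation}\label{Hv}
H'=\lambda(v_0+v_++v_-),\qquad v_0'=0,\qquad
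v_\pm'=\nu_\pm\Big(\lambda v_\pm+\frac{\alpha_\pm H}{1-y}\Big).
\end{equation}
Differentiating the jump condition in $s$ gives
$B(U_N-U_0)=-\partial_sU_N$. By \eqref{shock} the initial values are
$H(0)=0$ and $v_i(0)=C_0a_i$, where $C_0=2\tau_0K/((\gamma+1)Q)>0$.

With the contour of \eqref{R}, define the entire functions
\[
G(t)=\frac1{2\pi i}\oint\frac{e^{\lambda t\sigma}\Phi(\sigma)}\sigma\,d\sigma,
\qquad
G_i(t)=\frac1{2\pi i}\oint
\frac{e^{\lambda t\sigma}\Phi(\sigma)}{\sigma(\sigma-\nu_i)}\,d\sigma .
\]
They satisfy $G(0)=1$, $G_i(0)=0$ and $\dot G_i=\lambda(G+\nu_iG_i)$. Since
\[
\frac1\Phi\frac{d\Phi}{d\sigma}=-\sum_\pm\frac{\alpha_\pm\nu_\pm}{\sigma(\sigma-\nu_\pm)},
\]
an integration by parts also gives $t\dot G=\sum_\pm\alpha_\pm\nu_\pm G_\pm$.
These identities and \eqref{Hv} show that
\[
G(1-y)H(y)+\sum_iG_i(1-y)v_i(y)
\]
is constant on $[0,1)$. At $y=0$ it equals $C_0R(\lambda)$. As $y\to1$ it
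tends to $H(1)$, because the $v_i$ grow at most logarithmically. Thus
\begin{equation}\label{Xi1}
\Xi_\infty(1)=C_0\,e^{-\lambda}R(\lambda).
\end{equation}

\medskip
\emph{Step 4: signs.}
Let $U_1$ be $U_N$ or $U_0$, and put $\Delta=\tau_1-\tau_b=p_b-p_1=u_b-u_1$.
Then
\[
U_b-U_1=F_b-F_1=\big(-\Delta,\ \Delta,\ (p_b+u_b)\Delta-\Delta^2\big),
\]
and \eqref{grad} gives
\begin{equation}\label{sign}
n_b\cdot(U_b-U_1)=\Delta\Big(c_b^2+c_b-\frac{(\gamma-1)\Delta}{\tau_b}\Big).
\end{equation}
For $U_1=U_N$ we have $\Delta<0$, so \eqref{sign} is negative. For $U_1=U_0$
we have $0<\Delta<p_b$, so it is positive. We set
\[
C_1=-C_0\,n_b\cdot(U_b-U_N)>0,\qquad C_2=n_b\cdot(U_b-U_0)>0 .
\]
The error in \eqref{point} is $O(\E^2\sqrt\ve)$ and tends to zero. The first
limit therefore follows from \eqref{D0} and \eqref{Xi1}.

For $\lambda=0$ the solution of \eqref{good} is $\xi=1$, $j=\bar U-U_0$, so
$\D_0(0)=C_2$ exactly. By \eqref{D0} and Cauchy's estimates,
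$\theta^{-1}d\D_0/d\lambda$ converges uniformly near $\lambda=0$, and the
limit has the value $-C_1R'(0)$ at $0$. Hence
$\D_0(\zeta/\theta)\to C_2-C_1R'(0)\zeta$. The second limit follows from
\eqref{point}, which is uniform up to the vertex of $\Sigma$.
\end{proof}

The last step is to locate the zeros of $R$. The argument is the one used for
characteristic equations of advanced type, see Bellman and Cooke \cite{BC}.

\begin{theorem}\label{roots}
Let $\gamma>1$, $0<m<1$ and $c_N^2>\gamma$. There are $\mu>0$ and zeros
$\lambda_n$ of $R$ such that
\[
\Im\lambda_n\to\infty,\qquad \Re\lambda_n=\mu\log\Im\lambda_n+O(1).
\]
\end{theorem}

\begin{proof}
Write $c=c_N$ and $R=(2\pi i)^{-1}\oint e^{\lambda\sigma}g(\sigma)\,d\sigma$,
where
\[
g(\sigma)=\sigma^{-K}(\sigma-\nu_+)^{-\alpha_+}(\sigma-\nu_-)^{-\alpha_-}
\sum_i\frac{a_i}{\sigma-\nu_i}.
\]
Near $\nu_i$, each branch of $g$ is $(\sigma-\nu_i)^{-\kappa_i-1}$ times a
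nonvanishing holomorphic function. Since $a_0,a_+>0$, we have $\kappa_0=K>1$
and $\kappa_+=\alpha_+<0$. The numerator of the sum is a quadratic polynomial,
so $\kappa_-\in\{\alpha_-,\alpha_--1,\alpha_--2\}$, and $\kappa_-=\alpha_-$
unless $a_-=0$. By \eqref{shock}, $\gamma<c^2<2\gamma/(\gamma-1)$, whence
$\gamma<3$. It follows that $0<\alpha_-<K$. Thus $\kappa_0>\kappa_\pm$.

We claim that $\kappa_+$ and $\kappa_-$ are not both negative integers. If
$\kappa_-$ is a negative integer, then $\alpha_-=1$ and $a_-=0$. These
equations say that $\gamma=2c-1$ and $m=2/c-1$. Substituting them in the
formula for $c^2$ in \eqref{shock} gives $(c-1)^2(c^2-2)=0$, so $c=\sqrt2$.
Then $\kappa_+=-(c+1)/(c-1)$ is irrational, which proves the claim.

Let $\pi/4\le\arg\lambda\le3\pi/4$. Continue $g$ from the lower half-plane to
the plane cut along the rays $\nu_i+i[0,\infty)$, and deform the contour into
three loops around these rays. Watson's lemma for loop integrals
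\cite[Chapter 4]{Ol} gives
\[
R(\lambda)=\sum_{i\in\mathcal I}e^{\nu_i\lambda}\lambda^{\kappa_i}
\big(\Gamma_i+O(|\lambda|^{-1})\big)\qquad\text{as }|\lambda|\to\infty .
\]
Here $\mathcal I$ consists of the indices for which $\kappa_i$ is not a
negative integer, and $\Gamma_i$ is a nonzero multiple of
$1/\Gamma(\kappa_i+1)$. For the other indices $g$ is holomorphic on the ray
and the loop integral vanishes. By the claim, $\mathcal I$ contains $0$ and at
least one other index.

Let $\mu=\min(K-\kappa_i)/\nu_i>0$, where the minimum is over
$\mathcal I\setminus\{0\}$, and let $\mathcal J$ be the set of minimisers.
Choose $\omega_n\to\infty$ such that $e^{i\nu_\pm\omega_n}$ converge. Then,
locally uniformly in $\zeta\in\mathbb C$,
\[
\omega_n^{-K}R\big(i\omega_n+\mu\log\omega_n+\zeta\big)\to
\tilde\Gamma_0+\sum_{i\in\mathcal J}\tilde\Gamma_i\,e^{\nu_i\zeta},
\]
with nonzero constants $\tilde\Gamma_i$. The limit has a zero. Otherwise it
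would be a single exponential, by Hadamard's factorisation theorem,
contradicting the linear independence of distinct exponentials. Hurwitz's
theorem now gives the zeros $\lambda_n$.
\end{proof}

\section{Onset and Nonlinear Growth of the Instability}

In this section the wave is overdriven and $\E,k$ are fixed. We use the
variables $W=(\tau,u,p,z)$ and the coordinate $y=x_s(t)-x$ attached to the
shock, whose speed is $s=\dot x_s$. The problem becomes
\begin{equation}\label{prim}
\partial_tW+\big(s-\mathsf A(W)\big)\partial_yW=\mathsf Q(W)\quad(y>0),\qquad
W(0,t)=W_N(s(t)).
\end{equation}
Here $\mathsf A(W)V=(-V_u,\,V_p,\,c^2V_u,\,0)$ and
$\mathsf Q=(0,\,0,\,(\gamma-1)qr/\tau,\,-r)$. The characteristic components of
a perturbation $V$ are
\[
V_\pm=V_p\pm\bar cV_u,\qquad V_0=V_p+\bar c^2V_\tau,\qquad V_z ,
\]
and we put $\beta_z=1$. By \eqref{shock}, $(\partial_sW_N)_+>0$.

We first show that stability is lost in the oscillatory way that precedes a
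Hopf bifurcation. The low- and high-frequency facts in the proof are known
\cite{E62,JLW,LZ,Z12}, and we include their short derivation. The new
ingredient is an unstable endpoint.

\begin{theorem}\label{hopf}
Let $q_1<q_{CJ}$ satisfy \textup{(H)}, and fix $\E$ and $k$ so that
Theorem~\ref{main}(i) holds for $q=q_1$. Let $q$ vary in $[0,q_1]$. Then $\D$
extends holomorphically across the imaginary axis, and there are
$q_c\in(0,q_1)$ and $\omega>0$ with the following properties. For $q\le q_c$
there is no unstable eigenvalue. For $q=q_c$ we have $\D(\pm i\omega)=0$. For
a sequence $q_n\downarrow q_c$ there are unstable eigenvalues converging to
$\pm i\omega$.
\end{theorem}

\begin{proof}
All estimates are uniform in $q\in[0,q_1]$. The $\beta_i$ are bounded, and
$\bar z+\bar\tau'\le Ce^{-\kappa y}$, where $\kappa=ke^{-\E/T_b}$. If
$\Re\lambda>-\eta$, variation of constants in \eqref{XY} gives
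$|X|+|Y|\le C(\lambda)(1+y)e^{C\eta y}$, with $C(\lambda)$ locally bounded.
For small $\eta$ the derivative $X_+'$ is therefore integrable. So $\D$ is
holomorphic in $\Re\lambda>-\eta$ and continuous in $q$.

By \eqref{sign}, $\D(0)=n_b\cdot(U_b-U_0)>0$ for all $q$. For $q=0$ we have
$\bar\tau'=0$. Then $X_+$ is a nonzero constant, and $\D$ has no zeros.

Next let $\Re\lambda\ge0$ and let $|\lambda|$ be large. The characteristic
components of $V=\delta W$ satisfy $V_i'=-\lambda\beta_iV_i+(\Theta V)_i$,
where $\Theta$ does not depend on $\lambda$. The matrix $\Theta$ converges at
the rate $e^{-\kappa y}$, and $\Theta'=O(e^{-\kappa y})$. Only the $z$-column
of the limit is nonzero, and its diagonal entry is $-\kappa$.

Multiply $V$ by $\exp(\lambda\int_0^y\beta_+)$, multiply the $z$-component
further by $e^{\kappa y/2}$, and call the result $S$. Then
\[
S_i'=-\big(\lambda(\beta_i-\beta_+)+k_i\big)S_i+(\tilde\Theta S)_i,\qquad
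|\tilde\Theta|+|\tilde\Theta'|\le Ce^{-\kappa y/2},
\]
where $k_z=\kappa/2$ and $k_i=0$ otherwise. Hence $|S|\le C|S(0)|$. For
$i\ne+$ we substitute
\[
S_i=\frac{(\tilde\Theta S)_i-k_iS_i-S_i'}{\lambda(\beta_i-\beta_+)}
\]
in the equation for $S_+$ and integrate by parts. This gives
\[
S_+(\infty)=S_+(0)\exp\Big(\int_0^\infty\tilde\Theta_{++}\Big)
+O\big(|S(0)|/|\lambda|\big).
\]
Now $\delta W(0)=-\lambda\,\partial_sW_N-\bar W'(0)$ and
$(\partial_sW_N)_+>0$. So $S_+(\infty)\neq0$ for $|\lambda|\ge L$, with $L$
independent of $q$. Since $\lambda j_+=(1-\bar c)V_++O(|V_z|)$, the number
$S_+(\infty)$ is a nonzero multiple of $\lambda\D(\lambda)$. Thus $\D$ has no
zeros with $\Re\lambda\ge0$ and $|\lambda|\ge L$.

Let $q_c$ be the infimum of the values of $q$ for which there is an unstable
eigenvalue. By Rouch\'e's theorem this set is relatively open in $[0,q_1]$. It
contains $q_1$, and by the bound just proved it misses a neighbourhood of $0$.
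Hence $0<q_c<q_1$, and $q_c$ is not in the set. Take $q_n\downarrow q_c$ in
the set. The corresponding unstable eigenvalues are bounded, so a subsequence
converges to a zero of $\D$ for $q=q_c$. This zero lies on the imaginary axis
and is not $0$. Its conjugate is also a zero.
\end{proof}

Finally we pass from linear to nonlinear instability. We use the classical
power series parametrisation of an unstable manifold, see for example
\cite{CFL}. On the positive real axis the resolvent gains a derivative, and so
the series converges although \eqref{prim} is quasilinear.

\begin{theorem}\label{nonlinear}
Let $q<q_{CJ}$, assume \textup{(H)}, and let $\E$ be large. There are
$\lambda_*,\eta>0$ and a $C^1$ solution $(W,s)$ of \eqref{prim} for $t\le0$
such that $s(0)\ne1$ and
\[
|s(t)-1|+\sup_{y\ge0}e^{\eta y}\big(|W-\bar W|+|\partial_yW-\bar W'|\big)
\le Ce^{\lambda_*t}.
\]
In particular, arbitrarily small perturbations produce a fixed change in the
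shock speed, and the family of translates of the wave is nonlinearly unstable.
\end{theorem}

\begin{proof}
By Theorem~\ref{main}(i) and the high-frequency bound above, there is a
largest positive eigenvalue $\lambda_*$. Put $V=W-\bar W$ and $\sigma=s-1$.
For the time dependence $e^{\lambda t}$, the linearisation of \eqref{prim}
with source terms is
\begin{equation}\label{resolvent}
\lambda V+\big(1-\mathsf A(\bar W)\big)V'+\mathsf C(y)V+\sigma\bar W'=f,\qquad
V(0)-\sigma\,\partial_sW_N=g ,
\end{equation}
where $\mathsf C$ is bounded and converges exponentially. For $f=g=0$ this is
\eqref{lin}, by the substitution $V=\delta W+\psi\bar W'$,
$\sigma=-\lambda\psi$. Thus for $\lambda=\lambda_*$ there is a real decaying
solution $(V_1,\sigma_1)$ with $\sigma_1\ne0$.

Let $\|V\|=\sup e^{\eta y}|V|$. We take $\eta>0$ so small that
$\eta<\lambda_*\inf\beta_-$ and that $\bar W'$, $V_1$, $V_1'$ have finite
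norm. Let $\lambda=n\lambda_*$ with $n\ge2$. The limiting homogeneous system
at $y=\infty$ has the exponents $-\lambda\beta_+>0$, $-\lambda\beta_-$,
$-\lambda$ and $-\lambda-\kappa$, and the last three are below $-\eta$. By the
exponential dichotomy \cite{Co}, for continuous $f$ with $\|f\|<\infty$ the
solution of \eqref{resolvent} has finite norm exactly when one affine equation
for $\sigma$ holds. The coefficient of $\sigma$ in this equation is nonzero,
because $\lambda$ is not an eigenvalue. So \eqref{resolvent} is uniquely and
boundedly solvable.

For large $n$ we integrate the equation for $V_+$ backwards from infinity and
the other characteristic equations forwards. This gives
\[
\|V_+\|\le\frac Cn\big(\|f\|+\|V\|+|\sigma|\big),\qquad
\|V_i\|\le|V_i(0)|+\frac Cn\big(\|f\|+\|V\|+|\sigma|\big)\quad(i\ne+).
\]
Since $(\partial_sW_N)_+\ne0$, the boundary condition gives
$|\sigma|+|V(0)|\le C(|V_+(0)|+|g|)$. We absorb the terms with the factor
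$1/n$ and use the equation to estimate $V'$. Together with the finitely many
remaining values of $n$, this proves
\begin{equation}\label{gain}
n\big(\|V\|+|\sigma|\big)+\|V'\|\le C\big(\|f\|+n|g|\big)\qquad
\text{for all }n\ge2 .
\end{equation}

Consider the Banach spaces of real series
$\sum_{n\ge1}e^{n\lambda_*t}(V_n,\sigma_n)$ and
$\sum_{n\ge2}e^{n\lambda_*t}(f_n,g_n)$, with the norms
\[
\sum_n\big(n\|V_n\|+n|\sigma_n|+\|V_n'\|\big)\qquad\text{and}\qquad
\sum_n\big(\|f_n\|+n|g_n|\big).
\]
The functions $\mathsf A$, $\mathsf Q$ are analytic near the closure of the
range of $\bar W$, and $W_N$ is analytic near $s=1$. The nonlinear remainder
in \eqref{prim} is at least quadratic in $(V,V',\sigma)$ and is affine in
$V'$. Its boundary part depends only on $\sigma$. Since $\ell^1$ with the
weight $1$ or $n$ is a convolution algebra, the remainder is an analytic map
from a small ball in the first space to the second, and it vanishes to second
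order at the origin.

Fix the first term of the series to be $\epsilon(V_1,\sigma_1)$. By
\eqref{gain} and the contraction principle, for small $\epsilon\ne0$ the
equations for $n\ge2$ have a solution of norm $O(\epsilon^2)$. The series and
its first derivatives converge uniformly for $t\le0$, and they satisfy the
stated bound. Finally $s(0)-1=\epsilon\sigma_1+O(\epsilon^2)\ne0$.
\end{proof}

\section{Discussion and Conclusions}

We have proved that the ZND detonation of an ideal gas with one Arrhenius
reaction is unstable in one dimension for all large activation energies,
provided that the burnt gas is hotter than the von Neumann state. The result
covers self-sustained Chapman--Jouguet waves as well as overdriven ones. It
confirms the slow mode and the oscillatory modes predicted formally in
\cite{BL,BN}. The limit system \eqref{limsys} is our form of the
induction-zone problem considered in \cite{BN}. What is added here is the
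convergence of the full problem to it, its solution \eqref{R}, and a proof
that it has unstable roots for all admissible parameters.

The formula for $R$ displays the mechanism. Sound emitted by the fire travels
to the shock and changes its strength. The response returns to the fire as
sound and as a change of entropy, which shifts the time of ignition. The round
trip by way of the entropy wave takes the time $\nu_+=1+1/(c_N-1)$, and this
is the longest delay in \eqref{R}. As in the gene network of \cite{CPS}, the
equations contain no delay of their own. It arises from transport between two
separated sites. In contrast to that model, the gain of the loop grows with
frequency, which is why the number of unstable modes is unbounded.

Several questions remain. Our estimates give no practical value for the
threshold in $\E$. They do not cover $T_b\le T_N$, where the reaction does not
finish in a thin fire. The results of Section~4 are restricted to overdriven
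waves. Finally, Theorem~\ref{hopf} is a spectral statement. We have not shown
that the critical pair is simple or that it crosses with nonzero speed, and we
have not constructed time-periodic solutions. Verifying these conditions, and
combining them with the viscous theory of \cite{TZ,Z11}, is the natural route
to an existence proof for galloping detonations.

\begin{thebibliography}{99}
\bibitem{Al} S.~Alinhac, Existence d'ondes de rar\'efaction pour des
syst\`emes quasi-lin\'eaires hyperboliques multidimensionnels, \emph{Comm.
Partial Differential Equations} 14 (1989).
\bibitem{BC} R.~Bellman and K.~L. Cooke, \emph{Differential-Difference
Equations}, Academic Press, 1963.
\bibitem{BL} J.~D. Buckmaster and G.~S.~S. Ludford, The effect of structure on
the stability of detonations I. Role of the induction zone, \emph{Twenty-First
Symposium (International) on Combustion} (1986).
\bibitem{BN} J.~Buckmaster and J.~Neves, One-dimensional detonation stability:
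the spectrum for infinite activation energy, \emph{Phys. Fluids} 31 (1988).
\bibitem{CFL} X.~Cabr\'e, E.~Fontich and R.~de la Llave, The parameterization
method for invariant manifolds I, \emph{Indiana Univ. Math. J.} 52 (2003).
\bibitem{CPS} M.~Chaplain, M.~Ptashnyk and M.~Sturrock, Hopf bifurcation in a
gene regulatory network model: molecular movement causes oscillations,
arXiv:1404.0661.
\bibitem{Co} W.~A. Coppel, \emph{Dichotomies in Stability Theory}, Lecture
Notes in Mathematics 629, Springer, 1978.
\bibitem{Da} E.~N. Dancer, On uniqueness and stability for solutions of
singularly perturbed predator-prey type equations with diffusion, \emph{J.
Differential Equations} 102 (1993).
\bibitem{E62} J.~J. Erpenbeck, Stability of steady-state equilibrium
detonations, \emph{Phys. Fluids} 5 (1962).
\bibitem{E63} J.~J. Erpenbeck, Structure and stability of the square-wave
detonation, \emph{Ninth Symposium (International) on Combustion} (1963).
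\bibitem{E64} J.~J. Erpenbeck, Stability of idealized one-reaction
detonations, \emph{Phys. Fluids} 7 (1964).
\bibitem{FD} W.~Fickett and W.~C. Davis, \emph{Detonation}, University of
California Press, 1979.
\bibitem{JLW} H.~K. Jenssen, G.~Lyng and M.~Williams, Equivalence of
low-frequency stability conditions for multidimensional detonations in three
models of combustion, \emph{Indiana Univ. Math. J.} 54 (2005).
\bibitem{LWZ} O.~Lafitte, M.~Williams and K.~Zumbrun, The Erpenbeck high
frequency instability theorem for Zeldovitch--von Neumann--D\"oring
detonations, \emph{Arch. Ration. Mech. Anal.} 204 (2012).
\bibitem{LS} H.~I. Lee and D.~S. Stewart, Calculation of linear detonation
instability: one-dimensional instability of plane detonation, \emph{J. Fluid
Mech.} 216 (1990).
\bibitem{LZ} G.~Lyng and K.~Zumbrun, One-dimensional stability of viscous
strong detonation waves, \emph{Arch. Ration. Mech. Anal.} 173 (2004).
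\bibitem{Ol} F.~W.~J. Olver, \emph{Asymptotics and Special Functions},
Academic Press, 1974.
\bibitem{Sh} G.~J. Sharpe, Linear stability of idealized detonations,
\emph{Proc. R. Soc. Lond. A} 453 (1997).
\bibitem{Short} M.~Short, An asymptotic derivation of the linear stability of
the square-wave detonation using the Newtonian limit, \emph{Proc. R. Soc.
Lond. A} 452 (1996).
\bibitem{TZ} B.~Texier and K.~Zumbrun, Transition to longitudinal instability
of detonation waves is generically associated with Hopf bifurcation to
time-periodic galloping solutions, \emph{Comm. Math. Phys.} 302 (2011).
\bibitem{Za} R.~M. Zaidel, The stability of detonation waves in gaseous
mixtures, \emph{Dokl. Akad. Nauk SSSR} 136 (1961).
\bibitem{Z11} K.~Zumbrun, Stability of detonation profiles in the ZND limit,
\emph{Arch. Ration. Mech. Anal.} 200 (2011).
\bibitem{Z12} K.~Zumbrun, High-frequency asymptotics and one-dimensional
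stability of Zel'dovich--von Neumann--D\"oring detonations in the small-heat
release and high-overdrive limits, \emph{Arch. Ration. Mech. Anal.} 203
(2012).
\bibitem{Z17} K.~Zumbrun, Recent results on stability of planar detonations,
in \emph{Shocks, Singularities and Oscillations in Nonlinear Optics and Fluid
Mechanics}, Springer INdAM Series 17, 2017.
\end{thebibliography}

\end{document}
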